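# The Chern–Ricci flow on Hopf manifolds: a uniform bound for all initial metrics, and collapse to circles and to points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chern–Ricci flow on any Hopf manifold, starting at any Hermitian metric $\omega_0$, satisfies $\omega(t)\le C\omega_0$ up to the singular time. On every primary Hopf surface of class 1, we show that the flow from the Gauduchon–Ornea metric converges to a circle, while the flows from some arbitrarily close Gauduchon metrics converge to a point. We also construct solutions in the $\partial\bar\partial$-class of the Gauduchon–Ornea metric that collapse to a point, do not converge uniformly, and have Type II scalar curvature. Thus the circle conjecture and the smooth convergence conjecture for Hopf surfaces are false in general.

## 1. Introduction

Write $dd^c=i\partial\bar\partial$, and measure distances with the Riemannian metric $\omega(\cdot,J\cdot)$. On a compact complex $n$-manifold, the Chern–Ricci flow $\partial_t\omega=-\mathrm{Ric}(\omega)$, $\omega(0)=\omega_0$, is equivalent to
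$$\omega(t)=\omega_t+dd^c\varphi,\qquad \omega_t=\omega_0-t\,\mathrm{Ric}(\omega_0),\qquad \dot\varphi=\log\frac{\omega(t)^n}{\omega_0^n},\qquad\varphi(0)=0. \tag{1.1}$$
Its maximal existence time $T$ is the supremum of those $t$ for which $\omega_t+dd^cu>0$ for some smooth $u$ [TW2].

A *Hopf manifold* is a compact complex manifold with a finite unramified cover $(\mathbb C^n\setminus\{0\})/\langle\gamma\rangle$, where $n\ge2$ and $\gamma^{-1}$ is an automorphism contracting $\mathbb C^n$ to $0$. By Kodaira [K], this includes all Hopf surfaces.

The primary Hopf surfaces of class 1 are the quotients $M_{\alpha,\beta}$ with $\gamma(z_1,z_2)=(\alpha z_1,\beta z_2)$ and $1<|\alpha|\le|\beta|$. Put $\ell=\log|\alpha\beta|$, $k_1=\ell^{-1}\log|\alpha|$ and $k_2=1-k_1$. Define a function $s$ on $\mathbb C^2\setminus\{0\}$ by
$$|z_1|^2e^{-2k_1s}+|z_2|^2e^{-2k_2s}=1 .$$
Then $s\circ\gamma=s+\ell$, and the following objects descend to $M_{\alpha,\beta}$:
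$$\Theta=i\partial s\wedge\bar\partial s,\qquad\sigma=dd^cs,\qquad\hat\omega=\Theta+\sigma,\qquad V=2k_1z_1\partial_{z_1}+2k_2z_2\partial_{z_2}.$$
The form $\hat\omega$ is the Gauduchon–Ornea metric [GO].

### Previous results

Tosatti and Weinkove [TW2] proved $\omega(t)\le C\omega_0$ when $\gamma$ is diagonal with eigenvalues of equal modulus and $\omega_0$ is in the $dd^c$-class of the standard metric. They showed that the explicit solution starting at the standard metric converges to a circle [TW3]. Edwards [E] extended the upper bound to $\omega_0=\hat\omega+dd^c\psi$ on every $M_{\alpha,\beta}$. To my knowledge these are the best results so far; see the survey [TW4] and the recent account in [AC]. For class 0 and secondary Hopf surfaces, [TW4] records only finite-time volume collapse.

Convergence to a circle is conjectured in [E], and in [TW4] for all initial metrics when $|\alpha|=|\beta|$. Fang, Tosatti, Weinkove and Zheng [FTWZ, §4] made the "optimistic conjecture" that $\omega(t)$ converges smoothly on every Hopf surface. Shen and Smith [SS] proved two-sided volume form bounds and a Type I scalar curvature bound for the continuity equation on $M_{\alpha,\beta}$, and noted that both are unknown for the flow.

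### New results

**Theorem A.** *Let $M$ be any Hopf manifold and $\omega_0$ any Hermitian metric on $M$. Then $T<\infty$ and*
$$\omega(t)\le C\omega_0\quad\text{on }M\times[0,T).$$
*As $t\to T$, the potential $\varphi(t)$ converges in $C^{1,\delta}$ for every $\delta\in(0,1)$.*

In the next three theorems $M=M_{\alpha,\beta}$ and $T=\frac12$. Limits of metric spaces are Gromov–Hausdorff limits.

**Theorem B.** *Let $\omega_0=\hat\omega+dd^c\psi>0$.*

1. *We have $\omega(t)\to\Theta$ as currents. Every sequence $t_i\to\frac12$ has a subsequence along which $(M,\omega(t))$ converges to a circle of length $\Lambda\in[0,\ell/\sqrt2]$, where $\Lambda=0$ means a point.*
2. *If $(V-\bar V)\psi=0$, then $\Lambda\ge\ell/\sqrt{2K}$, where $K=\max(1+V\bar V\psi)$. Hence the diameter-normalized flow converges to a round circle.*
3. *If $V\psi=0$, in particular if $\omega_0=\hat\omega$, then $(M,\omega(t))$ converges to the circle of length $\ell/\sqrt2$.*

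**Theorem C.** *Let $q$ be a nonconstant smooth real function on $M$ with $Vq=0$. Put $\eta=\partial(s+iq)$ and $\Theta_q=i\eta\wedge\bar\eta$. Then $\Theta_q+\sigma$ is a Gauduchon metric, and the flow from every metric in its $dd^c$-class converges to a point.*

Small multiples of $q=|z_1|^2e^{-2k_1s}$ give such metrics arbitrarily $C^\infty$-close to $\hat\omega$ on every $M_{\alpha,\beta}$. The last theorem shows that the circle conjecture fails even in the exact setting of [E].

**Theorem D.** *Let $1<\alpha<\beta$ be real, with $\log\alpha/\log\beta$ sufficiently small. There are a metric $\omega_0=\hat\omega+dd^c\psi$ and a circle $\Gamma\subset M$ with the following properties.*

1. *We have $\omega(t)\ge c\,\hat\omega$ at the points of $\Gamma$, with $c>0$ independent of $t$. So $\omega(t)$ does not converge uniformly, and $C^{1,\delta}$ cannot be replaced by $C^2$ in Theorem A.*
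2. *On each compact subset of $M\setminus\Gamma$, we have $\omega(t)^2\le\exp\big(-(1-2t)^{-1/50}\big)\hat\omega^2$ for $t$ near $\frac12$. At each point of $M\setminus\Gamma$, the Chern scalar curvature $R$ satisfies $\limsup_{t\to1/2}(1-2t)^{1+1/50}R=\infty$.*
3. *The spaces $(M,\omega(t))$ converge to a point.*

By contrast, Jian and Song [JS] establish a Type I scalar curvature bound at all finite-time singularities of the compact Kähler–Ricci flow.

## 2. Proof of Theorem A

Let $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$. Along the flow, $(\partial_t-\Delta)R=|\mathrm{Ric}|^2\ge R^2/n$. The maximum principle gives
$$\ddot\varphi=-R\le\min(C,\,n/t).\tag{2.1}$$
In particular, $\dot\varphi\le C$ on bounded time intervals.

The flow lifts to finite covers, so we may assume $M=(\mathbb C^n\setminus\{0\})/\langle\gamma\rangle$. By the Poincaré–Dulac theorem [RR, Appendix], we may assume that $\gamma$ is triangular:
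$$\gamma_j(z)=\alpha_jz_j+P_j(z_{j+1},\dots,z_n),\qquad|\alpha_j|>1 .$$
For a Hermitian metric $H$ on $T^{1,0}M$ with Chern curvature $F_H$, and a vector $X\ne0$, let $R^H_X$ be the real $(1,1)$-form $\langle iF_HX,X\rangle_H/|X|_H^2$.

**Lemma 2.1.** *We have $T<\infty$. With $A=1/T$, there are a metric $H$ and a constant $c>0$ such that $R^H_X+A\omega_T\ge3c\,\omega_0$ for all $X\neq0$.*

*Proof.* The subbundles $\mathrm{span}(\partial_1,\dots,\partial_j)$ descend to a holomorphic filtration of $T^{1,0}M$, with line bundle quotients $L_j$. On the cover, write $\omega_0^n=e^{-f}dV_{\rm Eucl}$. Then
$$\mathrm{Ric}(\omega_0)=dd^cf,\qquad f\circ\gamma=f+\log|\alpha_1\cdots\alpha_n|^2 .$$
Put $k_j=\log|\alpha_j|/\log|\alpha_1\cdots\alpha_n|\in(0,1)$.

The function $|z_n|^2e^{-k_nf}$ descends to $M$. For a Gauduchon metric $\omega_G$, the Poincaré–Lelong formula therefore gives $\int\mathrm{Ric}(\omega_0)\wedge\omega_G^{n-1}>0$. So $\int\omega(t)\wedge\omega_G^{n-1}$ decreases linearly, and $T<\infty$.

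We use the flow itself to put metrics on the $L_j$. Let $t_j=(1-k_j)T\in(0,T)$. The formula $|\partial_j|^2=\exp(-k_jf-A\varphi(t_j))$ defines a metric on $L_j$, whose curvature form $\theta_j$ satisfies
$$\theta_j+A\omega_T=A\big(\omega_0-t_j\mathrm{Ric}(\omega_0)+dd^c\varphi(t_j)\big)=A\,\omega(t_j)>0 .$$
So the required strict positivity holds for $\bigoplus L_j$.

We pass to $T^{1,0}M$ by the standard rescaling of extensions (cf. [DPS]). In a smooth splitting, the $\bar\partial$-operator of $T^{1,0}M$ is that of $\bigoplus L_j$ plus a strictly triangular term. Conjugation by a constant diagonal automorphism makes this term arbitrarily small in $C^1$. The Chern curvature of the direct sum metric is then arbitrarily close to that of $\bigoplus L_j$. Pulling this metric back by the automorphism gives $H$. ∎

**A second-order estimate.** Choose $\delta>0$ and $t_*<T$ such that
$$R^H_X+A'\omega_t\ge2c\,\omega_0\qquad\text{for }A\le A'\le(1+\delta)A,\quad t_*\le t\le T.\tag{2.2}$$
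Fix $t'\in(t_*,T)$. All constants below are independent of $t'$. Put $u=\varphi-\min_{M\times[t_*,t']}\varphi$, and let $\lambda$ be the largest eigenvalue of $g$ with respect to $H$. We claim that
$$\lambda\le Ce^{Au}\quad\text{on }M\times[t_*,t'].\tag{2.3}$$

Consider $Q=\log\lambda+\phi(u)$, where $\phi(u)=-Au+\delta e^{-Au}$. The use of a convex term to absorb torsion is due to Phong and Sturm [PS]. It suffices to bound $Q$ at a maximum point with $t>t_*$.

Extend a unit top eigenvector at this point to a local holomorphic vector field $X$ with $\nabla^HX=0$ at the point. Choose coordinates with $X=\partial_1$. By compactness of the unit sphere bundle, these choices can be made with uniform bounds. The smooth function $\log g_{1\bar1}-\log|X|^2_H+\phi(u)$ has a local maximum at the same point. At that point,
$$g_{1\bar1}=\lambda,\qquad dd^c\log|X|_H^2=-R^H_X,\qquad\partial\log g_{1\bar1}=-\phi'\,\partial u .$$

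Put $S=\mathrm{tr}_\omega\omega_0$. Since $\omega-\omega_0$ is closed, the quantities
$$\partial_1\partial_{\bar1}g_{j\bar k}-\partial_j\partial_{\bar k}g_{1\bar1}\qquad\text{and}\qquad\partial_1g_{j\bar1}-\partial_jg_{1\bar1}$$
equal the corresponding quantities for $g_0$, so they are bounded. The first bound and the flow equation give
$$(\partial_t-\Delta)g_{1\bar1}\le-|\partial_1g|_g^2+CS.$$
The second bound and Cauchy–Schwarz give
$$g_{1\bar1}|\partial_1g|^2_g\ \ge\ g^{j\bar k}\,\partial_1g_{j\bar1}\,\overline{\partial_1g_{k\bar1}}\ \ge\ |\partial g_{1\bar1}|_g^2-C\sqrt S\,|\partial g_{1\bar1}|_g .$$
Put $A'=-\phi'\in[A,(1+\delta)A]$. Using $\Delta\varphi=n-\mathrm{tr}_\omega\omega_t$ and (2.2), we get at the maximum point
$$\begin{aligned}0&\le\frac C\lambda\big(S+\sqrt S|\partial u|_g\big)-\mathrm{tr}_\omega(R_X^H+A'\omega_t)+A'(n-\dot\varphi)-\phi''|\partial u|_g^2\\&\le\Big(\frac C\lambda+\frac C{\lambda^2\phi''}-2c\Big)S+A'(n-\dot\varphi).\end{aligned}$$

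If $\lambda e^{-Au}$ is below a suitable fixed constant, then $Q$ is bounded. Otherwise the coefficient of $S$ is at most $-c$, because $\phi''=\delta A^2e^{-Au}$ and $u\ge0$. The arithmetic–geometric mean inequality gives $-\dot\varphi\le n\log(S/n)$, so $S\le C$. Then $\lambda\le CS^{n-1}e^{\dot\varphi}\le C$, and again $Q$ is bounded. This proves (2.3).

**The oscillation of $\varphi$.** As in [TW1], we deduce the zeroth-order estimate from the second-order one. Work at time $t'$, and put $v=\varphi(t')-\min\varphi(t')$. Since $\dot\varphi\le C$, we have $u\le v+C$. So (2.3) gives $\Delta_{\omega_0}v\le Ce^{Av}$.

Thus $w=e^{-Av}$ satisfies $\max w=1$ and $\Delta_{\omega_0}w\ge-C$. The local maximum principle [GT, Theorem 9.20], applied on a ball of radius $r$ about a maximum point, gives
$$1\le Cr^{-2n}\int_M w\,\omega_0^n+Cr^2.$$
Fixing $r$ small, we find $\int w\,\omega_0^n\ge C^{-1}$. Hence $v\le C$ on a set of volume at least $C^{-1}$.

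On the other hand, $dd^cv\ge-C\omega_0$ gives the standard bound $\int(\max v-v)\,\omega_0^n\le C$. It follows that $\max v\le C$. Now (2.3) gives $\omega(t')\le C\omega_0$.

**Convergence.** Put $v'=\varphi(t')-\max\varphi(t')\le0$. We have $\omega_t+\frac t{t'}dd^cv'\ge(1-\frac t{t'})\omega_0$ for $t\le t'$. Hence
$$\frac t{t'}v'+n\int_0^t\log\Big(1-\frac{\theta}{t'}\Big)d\theta$$
is a subsolution of (1.1), and so $\max\varphi(t')\ge-nT$. Therefore $\varphi$ and $dd^c\varphi$ are bounded, and $\varphi(t)$ is bounded in $W^{2,p}$ for every $p<\infty$. Since $\varphi-Ct$ is decreasing in $t$, the whole family converges in $C^{1,\delta}$ for every $\delta\in(0,1)$. ∎

## 3. Proofs of Theorems B and C

Let $M=M_{\alpha,\beta}$, and write $\varepsilon=1-2t$ from now on. We have $Vs=1$. So in local holomorphic coordinates $(\zeta,z)$ with $V=\partial_\zeta$,
$$s=\zeta+\bar\zeta+h(z),\qquad\sigma=ih_{z\bar z}\,dz\wedge d\bar z .$$
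Here $h_{z\bar z}>0$, because the level sets $\Sigma_c=\{s=c\}$ are ellipsoids. Let $\Omega$ be a constant multiple of $e^{-2s}dV_{\rm Eucl}$. It is a volume form on $M$ with Ricci form $2\sigma$. The forms $\Omega,\Theta,\sigma$ are invariant under the complex flow of $V$.

Let $q$ be real with $Vq=0$, allowing $q=0$. Then $\eta=d\zeta+(h+iq)_z\,dz$, so $\Theta_q+\sigma>0$. The coefficients of $\Theta_q$ depend only on $z$, and its $\zeta\bar\zeta$ coefficient is constant. Hence $dd^c\Theta_q=0$, and $\Theta_q+\sigma$ is Gauduchon.

The flow from $\omega_0=\Theta_q+\sigma+dd^c\psi$ is
$$\omega=\Theta_q+\varepsilon\sigma+dd^c\varphi,\qquad\dot\varphi=\log(\omega^2/\Omega),\qquad\varphi(0)=\psi .\tag{3.1}$$
This potential differs from the one in (1.1) by $\psi+t\log(\omega_0^2/\Omega)$, so Theorem A applies to it. By Stokes' theorem,
$$\int\omega^2=2\int\omega\wedge\Theta_q=2\varepsilon\int\sigma\wedge\Theta_q .\tag{3.2}$$
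Together with the characterization of $T$, this shows $T=\frac12$.

Let $D$ be the real rank two distribution $\ker\eta$. Let $d_t$ and $\tilde d_t$ be the distance functions of $\omega(t)$ on $M$ and on $\mathbb C^2\setminus\{0\}$. By Theorem A and Arzelà–Ascoli, any sequence of times tending to $\frac12$ has a subsequence along which they converge locally uniformly to pseudodistances $d_\infty$ and $\tilde d_\infty$.

**Lemma 3.1.** *Two points joined by a concatenation of flow lines of smooth sections of $D$ over $M$ have $d_\infty$-distance zero. The same holds for lifted flow lines and $\tilde d_\infty$.*

*Proof.* Let $X$ be a section of $D$, with flow $\Phi_\theta$. By (3.2), $\int|X|^2_{\omega(t)}\Omega\le C\varepsilon$. For fixed $\theta$, the $\omega(t)$-length of the flow line from $x$ to $\Phi_\theta(x)$ therefore has integral $O(\sqrt\varepsilon)$ over $x\in M$. So the continuous, deck-invariant function $\tilde d_\infty(x,\Phi_\theta x)$ vanishes identically. ∎

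As in [TW3], we combine this with Chow's theorem: on a connected manifold where $D$ is bracket generating, any two points are joined by such a concatenation.

The complexification of $D$ is spanned by $E=\partial_z-(h+iq)_z\partial_\zeta$ and $\bar E$. Define a real function $\tau$ by $dd^cq=\tau\sigma$. Then $V\tau=0$, and
$$[E,\bar E]=h_{z\bar z}W,\qquad W=(V-\bar V)+i\tau(V+\bar V),\qquad[E,W]=i(E\tau)(V+\bar V).\tag{3.3}$$

**Proof of Theorem C.** If $\tau$ were constant, then $q$ or $-q$ would be plurisubharmonic on $M$, hence constant. So $\{d\tau\ne0\}$ has a nonempty component $O$, which is invariant under the complex flow of $V$. By (3.3), $D$ is bracket generating on $O$. Thus $O$ lies in a single $D$-orbit.

The complex flow of $V$ preserves $D$ and $O$, so it preserves this orbit. Since $D$, $\mathrm{Re}\,V$ and $\mathrm{Im}\,V$ span $TM$, the orbit is all of $M$. By Lemma 3.1, every subsequential limit $d_\infty$ vanishes. ∎

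**Proof of Theorem B.** Now $q=0$. By (3.3), $D$ is a contact distribution on each $\Sigma_c$. So $\tilde d_\infty(x,y)$ depends only on $s(x)$ and $s(y)$.

Each $\Sigma_c$ separates $\mathbb C^2\setminus\{0\}$, so $\tilde d_\infty$ is additive along the $s$-axis. Hence
$$\tilde d_\infty(x,y)=|F(s(x))-F(s(y))|,$$
where $F$ is continuous and nondecreasing, and $F(s+\ell)=F(s)+\Lambda$ for some $\Lambda\ge0$.

Suppose $s(x),s(y)\in[0,\ell]$. A path from $x$ to $\gamma^my$ with $|m|\ge2$ crosses the level set through $\gamma y$ or $\gamma^{-1}y$, and the diameters of these level sets tend to zero. So only $|m|\le1$ matters in the limit of $d_t(x,y)=\min_m\tilde d_t(x,\gamma^my)$. The limit space is therefore $\mathbb R/\Lambda\mathbb Z$ if $\Lambda>0$, and a point if $\Lambda=0$.

The flow of $\frac12(V+\bar V)$ preserves $\Omega$ and increases $s$ at unit rate. Its squared speed is $\frac12(1+V\bar V\varphi)$, which has $\Omega$-mean $\frac12$. Averaging the lengths of its flow lines of duration $\ell$ gives $\Lambda\le\ell/\sqrt2$.

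Next, the identity $\int dd^c(\varphi^2)\wedge\Theta=0$ and (3.2) give
$$\int i\partial\varphi\wedge\bar\partial\varphi\wedge\Theta=-\int\varphi\,(\omega-\varepsilon\sigma)\wedge\Theta\le C\varepsilon.\tag{3.4}$$
So the $C^1$ limit $\varphi_T$ is constant along $D$, and is therefore a function of $s$. By (3.2),
$$0=dd^c\varphi_T\wedge\Theta=\varphi_T'(s)\,\sigma\wedge\Theta.$$
Thus $\varphi_T$ is constant, and $\omega(t)\to\Theta$ as currents. This proves (1).

Differentiating (3.1) along $V$ and $\bar V$ gives $(\partial_t-\Delta)V\bar V\varphi=-|\partial_\zeta g|_g^2\le0$. So for every $\psi$,
$$g(V,\bar V)=1+V\bar V\varphi\le K.\tag{3.5}$$
If $(V-\bar V)\psi=0$, then $(V-\bar V)\varphi=0$ by uniqueness, and $f=s+V\varphi$ is real. Since $\iota_V\omega=i\bar\partial f$, we have $|df|^2=2g(V,\bar V)\le2K$. Also $f\circ\gamma=f+\ell$. Hence $\tilde d_t(x,\gamma x)\ge\ell/\sqrt{2K}$, which proves (2). If $V\psi=0$, then $K=1$, and (3) follows. ∎

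## 4. Proof of Theorem D

We start from a potential with a well along $\Gamma$. We show that the well persists on neighbourhoods of $\Gamma$ much wider than $\sqrt\varepsilon$. Since $\varphi$ tends to a constant, it must then fall very fast elsewhere. The volume form therefore becomes extremely small away from $\Gamma$, and we show that this is incompatible with a limit circle.

### 4.1. A regularity lemma

Let $Q_r=B_r\times(-r^2,0]\subset\mathbb C^2\times\mathbb R$.

**Lemma 4.1.** *There are absolute constants $\eta_*,C>0$ with the following property. Let a Hermitian matrix $G$ and real functions $f,v$ be smooth on $Q_1$, with $G+(v_{j\bar k})>0$ and*
$$\dot v=\log\det(G+(v_{j\bar k}))-\log\det G+f .$$
*If $\|G-I\|_{C^{10}}\le\eta_*$ and $\|v\|_{C^0}+\|f\|_{C^{10}}\le\eta\le\eta_*$, then $\|v\|_{C^3(Q_{1/3})}\le C\eta$.*

*Proof.* Cut off $G-I$ and $f$ outside $B_{9/10}$, and regard them as data on a flat torus. The implicit function theorem, with zero initial value at $t=-1$, gives a solution $v^0$ of the same equation on $Q_{9/10}$ with $\|v^0\|_{C^4}\le C\eta$.

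We use Yu Wang's parabolic version [W, Corollary 1.2] of Savin's small perturbation theorem. It concerns $\dot v=F(D^2v,x,t)$, where $F$ is elliptic, and is smooth and uniformly elliptic in a $\delta$-neighbourhood of the jets of a $C^{3,1/2}$ solution $v^0$. It states that every solution $v$ sufficiently $C^0$-close to $v^0$ satisfies $\|v-v^0\|_{C^2}\le\delta$ and $\|v-v^0\|_{C^{2,1/2}}\le C$ on the half cylinder. The constants depend only on $\delta$, the norm of $v^0$, and the bounds for $F$ in that neighbourhood.

Our equation is thus uniformly parabolic along $v$ in the interior, and Schauder theory gives higher interior bounds. Finally, $v$ solves the linear equation $\dot v=a^{j\bar k}v_{j\bar k}+f$ with $a=\int_0^1(G+\theta (v_{j\bar k}))^{-1}d\theta$. The linear Schauder estimates give the bound $C\eta$. ∎

### 4.2. Coordinates and initial data

Write $k=k_1$ and $\kappa=k_2=1-k$. On $\{z_2\ne0\}$ put
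$$z_2=e^{2\kappa\zeta},\qquad z_1=ze^{2k\zeta},\qquad x=2\,\mathrm{Im}\,\zeta\in[-\pi/\kappa,\pi/\kappa].$$
Then $V=\partial_\zeta$, and $\gamma$ acts by $\zeta\mapsto\zeta+\ell/2$. We have $s=\zeta+\bar\zeta+h$, where $h\ge0$ is determined by
$$\mu:=|z_1|^2e^{-2ks}=|z|^2e^{-2kh}=1-e^{-2\kappa h}.$$
The function $\mu$ is smooth on $M$, with values in $[0,1]$. Since $dd^c\log\mu=-2k\sigma$ where $\mu>0$, we have $dd^c\mu\ge-2k\sigma$.

On $U=\{\mu\le\frac12\}$, $h$ is a smooth function of $|z|^2$, with all derivatives bounded uniformly in $k$. There $h=|z|^2/(2\kappa)+O(|z|^4)$ and $\mu=|z|^2(1+O(k))$, with corresponding bounds on derivatives.

Normalize $\Omega$ so that $\omega^2/\Omega=e^{2h}\det g$ in the coordinates $(\zeta,z)$. Put $y=\log|z|^2$ and $Z=2k\mu+2\kappa(1-\mu)\le2\kappa$. Differentiation gives $h_y=\mu/Z$ and $h_{yy}=4\kappa^2\mu(1-\mu)/Z^3$. Hence
$$(\Theta+\varepsilon\sigma)^2/\Omega=4\kappa^2Z^{-3}\varepsilon\ge\varepsilon/2\quad\text{on }M.\tag{4.1}$$

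We choose constants in this order: $a>0$ small, $L$ large, and $r_0>0$ small. Define
$$r_{j+1}=r_j^{1.1},\qquad\varepsilon_j=r_j^{2.3},\qquad t_j=(1-\varepsilon_j)/2 .$$
The smallness hypothesis of Theorem D is $k\le\varepsilon_0/(4L)$. Implied constants are absolute in §4.3, and depend only on $a$ and $L$ in §4.4.

Let $\chi=\chi(\mu)\in[0,1]$ be a cutoff equal to $1$ for $\mu\le\frac14$ and to $0$ for $\mu\ge\frac12$. Put
$$b(x,t)=-ae^{-\kappa^2t}\cos\kappa x,\qquad\psi=L\mu+\chi\,b(x,0),\qquad\Gamma=\{z=0,\ x=0\}.$$
Note that $\dot b=b_{xx}$. The positivity of $\hat\omega+dd^c\psi$ is checked in §4.3.

Let $\mathbb T$ be the two-torus acting on $M$ by real translations of $\zeta$ and rotations of $z_1$. By uniqueness, the solution $\varphi$ of (3.1) with $q=0$ is invariant under $\mathbb T$ and under complex conjugation. So it is a function of $(x,|z|,t)$, even in $x$.

Put $w=\sqrt L\,z$ and $d=(|w|^2+x^2)^{1/2}$, with $d=\infty$ on $\{z_2=0\}$. Let $m_j$ and $\lambda_j$ be the values of $\varphi$ and $\dot\varphi$ on $\Gamma$ at time $t_j$. By symmetry, the second-order Taylor polynomial of $\varphi(t_j)$ along $\Gamma$ is $m_j+P_j$, where $P_j=A_j|w|^2+B_jx^2$. Put
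$$v_j=\varphi-m_j-P_j-\lambda_j(t-t_j).$$

**Proposition 4.2.** *For all $j\ge0$:*

- (i) *$|A_j-1|\le a$ and $a/5\le B_j\le a$.*
- (ii) *On $\{d\le r_j\}\times[t_j-r_j^2,t_j]$, we have $|v_j|\le r_j^{-1}(d^2+t_j-t)^{3/2}$ and $|\dot v_j|\le1$.*
- (iii) *$\varphi(t_j)\ge m_j+\frac a{10}\min(d^2,r_j^2)$ on $M$.*

### 4.3. The case $j=0$

Let $L(t)=L-\sqrt L\int_0^t(1+|\log(1-2\theta)|)\,d\theta$, so that $L-\sqrt L\le L(t)\le L$. We claim that
$$\underline\varphi=L(t)\mu+\chi b+t\log L-2a^2t$$
is a subsolution on $M\times[0,t_0]$. Let $\underline\omega=\Theta+\varepsilon\sigma+dd^c\underline\varphi$.

On $U$, the matrix of $\underline\omega$ in the coordinates $(\zeta,z)$ is
$$\begin{pmatrix}1+\chi b_{xx}&O(1)\\O(1)&L+O(\sqrt L)\end{pmatrix}>0 .$$
Since $h\ge0$, for large $L$ we get
$$\log(\underline\omega^2/\Omega)\ge\log L+\chi\dot b-a^2-O(L^{-1/2})\ge\partial_t\underline\varphi.$$
Outside $U$ we have $\underline\omega\ge\Theta+(\varepsilon-2kL)\sigma\ge\frac12(\Theta+\varepsilon\sigma)$. By (4.1),
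$$\log(\underline\omega^2/\Omega)\ge\log(\varepsilon/8)\ge-\tfrac12\sqrt L(1+|\log\varepsilon|)+\log L\ge\partial_t\underline\varphi .$$
This proves the claim. Since $\underline\varphi(0)=\psi$, it also shows that $\omega_0>0$. By comparison, $\varphi\ge\underline\varphi$.

On $\{|z|<\frac12\}$, where $\chi=1$, put $\Psi=-\log(1-4|z|^2)$ and
$$\overline\varphi=(L/4+\sqrt L\,t)\Psi+b+t\log L+2a^2t .$$
We have $\Psi_{z\bar z}=4e^{2\Psi}$ and $h\le C\Psi$. Bounding the determinant by the product of the diagonal entries gives
$$\log\frac{(\Theta+\varepsilon\sigma+dd^c\overline\varphi)^2}\Omega\le\dot b+\log L+C\Psi+O(L^{-1/2})\le\partial_t\overline\varphi .$$
Also $\overline\varphi(0)\ge\psi$, and $\overline\varphi\to\infty$ as $|z|\to\frac12$. So $\varphi\le\overline\varphi$.

It follows that, for large $L$, the function $v=\varphi-|w|^2-b-t\log L$ satisfies $|v|\le2a^2$ on $\{|w|\le1\}\times[0,t_0]$. In the coordinates $(\zeta,w)$ it solves the equation of Lemma 4.1, with
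$$G=\mathrm{diag}(1+b_{xx},1)+O(1/L),\qquad f=\log\det G+2h-\dot b=O(a^2)$$
in $C^{10}$. Applying the lemma at scale $\frac12$ gives $\|v\|_{C^3}\le Ca^2$ on $\{d<\frac16\}\times(t_0-\frac1{36},t_0]$. Therefore
$$A_0=1+O(a^2),\qquad B_0=\tfrac12a\kappa^2e^{-\kappa^2t_0}+O(a^2)\in[a/4,a/2].\tag{4.2}$$
Taylor's theorem gives (ii), and gives (iii) where $d<\frac16$.

If $d\ge\frac16$, then either $|w|\ge\frac1{10}$, or $\chi=1$ and $|x|\ge\frac1{10}$. In both cases the subsolution gives
$$\varphi(t_0)-m_0\ge\tfrac12L\mu+\big(\chi b(x,t_0)-b(0,t_0)\big)-3a^2\ge ca-3a^2,$$
with $c>0$ absolute. For small $a$ and $r_0$, this completes (iii).

### 4.4. The inductive step

Assume (i)–(iii) up to index $j$, and write $\rho=r_j$ and $r=r_{j+1}$. Then
$$r^2=\rho^{2.2},\qquad\varepsilon_j=r^3/\rho=\rho^{2.3},\qquad\varepsilon_{j+1}=\rho^{2.53}.$$
We construct a barrier $\phi$ satisfying
$$dd^c\phi\ge-\tfrac12(\Theta+\varepsilon_{j+1}\sigma).\tag{4.3}$$
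Put $u=|z|^2/(2\kappa)$ and $N=(u^2+x^2)^{1/2}$. Note that $N\ge\rho$ implies $d\ge\rho$.

**The inner piece.** Fix a smooth function $\Upsilon$ on $[0,\infty)$ such that $\Upsilon(\theta)=\theta$ on $[0,200]$, $0<\Upsilon'\le1$, and $\theta\Upsilon'(\theta)$ is nondecreasing and bounded. Then $\Upsilon(\theta)\le C\log(2+\theta)$. On $\{N\le5\rho\}$ put
$$\phi_1=r^2\Upsilon(P_j/r^2)+C_1r^2|z|^2 .$$
From $\Upsilon''\ge-\Upsilon'/\theta$ and Cauchy–Schwarz,
$$dd^c\big(r^2\Upsilon(P_j/r^2)\big)\ge\Upsilon'\Big(dd^cP_j-\frac{i\partial P_j\wedge\bar\partial P_j}{P_j}\Big)\ge-2B_j\Upsilon'\,i\,d\zeta\wedge d\bar\zeta .$$
Now $i\,d\zeta\wedge d\bar\zeta\le2\Theta+C|z|^2\,i\,dz\wedge d\bar z$, and $|z|^2\Upsilon'(P_j/r^2)\le Cr^2$. So for a suitable fixed $C_1$ we have $dd^c\phi_1\ge-4a\Theta$. This gives (4.3) for $\phi_1$.

**The outer piece.** Let $c_0$ be a small absolute constant. Let $\chi_0\in[0,1]$ be a cutoff equal to $1$ on $[0,c_0]$ and to $0$ on $[2c_0,\infty)$. On $\{N\ge\rho\}$ put
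$$\phi_2=\rho^{2.1}-\rho^{2.6}\chi_0(N)N^{-1/2}.$$
Where $N\ge c_0$, we have $dd^c\phi_2\ge-C\rho^{2.6}(\Theta+\sigma)$, which implies (4.3).

Where $\rho\le N\le c_0$, use the frame $V$, $E=\partial_z-h_z\partial_\zeta$, in which $\Theta=\mathrm{diag}(1,0)$. For a function $\phi(x,|z|)$, the $V\bar V$, $E\bar V$ and $E\bar E$ entries of $dd^c\phi$ are
$$\phi_{xx},\qquad i\phi_{xz}-h_z\phi_{xx},\qquad\phi_{z\bar z}+|h_z|^2\phi_{xx}.$$
The last of these equals
$$\frac u{2\kappa}\Big(\phi_{uu}+\frac{\phi_u}u+(1+O(u))\phi_{xx}\Big).$$
Put $e=\rho^{2.6}N^{-5/2}\le\rho^{0.1}$. Since $(\partial_u^2+u^{-1}\partial_u+\partial_x^2)N^{-1/2}=-\frac14N^{-5/2}$, the three entries for $\phi_2$ are
$$O(e),\qquad O(|z|e),\qquad\frac{ue}{2\kappa}\Big(\frac14+O(u)\Big)\ge\frac{|z|^2e}{32}.$$
As $e$ is small, $\frac12\Theta+dd^c\phi_2\ge0$. So (4.3) holds for $\phi_2$.

**Gluing and comparison.** We have $0\le\phi_1\le Cr^2\log(1/r)<\frac12\rho^{2.1}$. Also $\phi_2=0<\phi_1$ on $\{N=\rho\}$, and $\phi_2\ge\frac12\rho^{2.1}$ on $\{N\ge4\rho\}$. Define
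$$\phi=\begin{cases}\phi_1,&N\le\rho,\\ \max(\phi_1,\phi_2),&\rho\le N\le5\rho,\\ \phi_2,&N\ge5\rho.\end{cases}$$
Locally, $\phi$ is a maximum of smooth functions satisfying (4.3).

We claim that $m_j+\phi\le\varphi(t_j)+C\rho^{2.3}$. Fix a large constant $C_2$, and consider three regions.

- Where $d\ge\rho$, we have $\phi\le\rho^{2.1}\le\frac a{10}\rho^2$, and (iii) applies.
- Where $C_2r\le d<\rho$, we have $\phi=\phi_1\le Cr^2\log(2+2d^2/r^2)+C_1r^2d^2\le\frac a{10}d^2$, and (iii) applies.
- Where $d\le C_2r$, we have $\phi\le P_j+Cr^4$, and (ii) gives an error of at most $Cr^3/\rho$.

By (4.3) and (4.1), the function
$$m_j+\phi-C\rho^{2.3}+\int_{t_j}^t\log\frac{1-2\theta}8\,d\theta$$
is a subsolution on $[t_j,t_{j+1}]$. The comparison principle applies to it, by using an active smooth branch at a contact point. With $\eta=\rho^{0.09}$ and $r_0$ small, we obtain
$$\varphi\ge m_j+\phi-\eta r^2\quad\text{on }M\times[t_j,t_{j+1}].\tag{4.4}$$

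**Regularity at the next scale.** By (i) and the equation, $|\lambda_j|\le C$. By (ii) and the bound $\ddot\varphi\le2/t$ from (2.1), we have $\dot\varphi\le C$ on $\{d\le8r\}\times[t_j,t_{j+1}]$. On $\{d\le8r\}$ we also have $\phi\ge P_j$. These facts, (4.4), and (ii) for $t\le t_j$ give
$$|v_j|\le2\eta r^2\quad\text{on }\{d\le8r\}\times[t_{j+1}-16r^2,\,t_{j+1}].$$

In the coordinates $(\zeta,w)$, the function $v_j$ solves the equation of Lemma 4.1. Here $G$ is the matrix of $\Theta+\varepsilon\sigma+dd^cP_j$, and
$$f=\log\det G+2h+\log L-\lambda_j.$$
The function $f$ vanishes on $\Gamma$ at time $t_j$.

Rescale parabolically by $4r$ about a point of $\Gamma$ at time $t_{j+1}$, and divide $v_j$ by $16r^2$. After rescaling, $G=\mathrm{diag}(1+2B_j,A_j)+O(r)$ and $f=O(r)$ in $C^{10}$. By Lemma 4.1, the rescaled function has $C^3(Q_{1/3})$ norm at most $C\eta$. By $\mathbb T$-invariance, this estimate covers $\{d\le r\}\times[t_{j+1}-r^2,t_{j+1}]$.

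In particular,
$$|A_{j+1}-A_j|+|B_{j+1}-B_j|\le Cr_j^{0.09}.$$
The sum $\sum_jr_j^{0.09}$ tends to zero with $r_0$. So (4.2) gives (i) for $j+1$.

The function $v_{j+1}$ is $v_j$ minus its parabolic second-order Taylor polynomial along $\Gamma$ at time $t_{j+1}$. So (ii) holds for $j+1$, even with an extra factor $C\eta$. This also gives (iii) where $d\le r$.

Where $d\ge r$, we have $\phi\ge\frac a5r^2$. Also $m_{j+1}\le m_j+3\eta r^2$. So (4.4) gives (iii) there. Proposition 4.2 is proved. ∎

### 4.5. Proof of (1) and (2)

From now on, constants may depend on the solution.

Since $[t_j,t_{j+1}]\subset[t_{j+1}-r_{j+1}^2,t_{j+1}]$, Proposition 4.2 gives $|\dot\varphi|\le C$ on $\Gamma\times[0,\frac12)$. Together with Theorem A, this gives $\omega(t)\ge c\hat\omega$ on $\Gamma$. The weak limit $\Theta$ is degenerate everywhere, so the convergence is not uniform. This proves (1).

By $\mathbb T$-invariance, $\varphi(t)$ is determined by its restriction to $\Sigma_0\cong S^3$. There the contact distribution $D$ satisfies the Poincaré inequality $\|\varphi-\varphi_{\rm mean}\|_{L^2}\le C\|d\varphi|_D\|_{L^2}$ [J]. By (3.4), the right side is $O(\sqrt\varepsilon)$. Since $\varphi(t)$ is uniformly Lipschitz and $\Sigma_0$ has dimension three,
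$$\mathrm{osc}\,\varphi(t)\le C\varepsilon^{1/5}.$$

For $t$ near $\frac12$, let $j$ be the largest index with $r_j^2\ge\varepsilon^{1/6}$. Then $t_j<t$ and $r_j^{2.2}<\varepsilon^{1/6}$. Moreover,
$$\varphi(t)\le m_j+C\varepsilon_j+C\varepsilon^{1/5}=m_j+o(r_j^2).$$
By (iii), $\varphi(t)-\varphi(t_j)\le-\frac a{20}r_j^2$ on $\{d\ge r_j\}$. Since $\ddot\varphi\le C$, on this set
$$\dot\varphi(t)\le\frac{\varphi(t)-\varphi(t_j)}{t-t_j}+C\le-c\,r_j^{-0.3}\le-c\,\varepsilon^{-1/44}.$$
This gives the volume form bound in (2).

Finally, $R=-\ddot\varphi$. A bound $R\le C\varepsilon^{-1-1/50}$ at a point outside $\Gamma$ would integrate to $-\dot\varphi\le C\varepsilon^{-1/50}$, contradicting the last display. This proves (2).

### 4.6. Proof of (3)

Suppose that (3) fails. By Theorem B, there is a sequence of times along which the limit is a circle of length $\Lambda>0$. All limits below are taken along this sequence.

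**Concentration of mass.** Let $\mathfrak m_t$ be the probability measure proportional to $\omega\wedge\Theta$. By (3.5), $g(V,\bar V)\le1+a$. Hence $\omega^2\le2(1+a)\,\omega\wedge\Theta$. By (3.2) and part (2),
$$\liminf\mathfrak m_t(O)\ge\frac1{1+a}\quad\text{for every neighbourhood }O\text{ of }\Gamma.\tag{4.5}$$

**A function with bounded gradient.** On $\{0\le s\le\ell\}$ put $f=\ell\min\big(1,\,2\tilde d_t(\cdot,\Sigma_0)/\Lambda\big)$. For late times, $f=\ell$ on $\Sigma_\ell$. So $f$ extends to a Lipschitz function with $f\circ\gamma=f+\ell$ and $|df|_{\omega(t)}\le C$.

Average $f-s$ over $\mathbb T$, which preserves $ds$ and acts by isometries. We may then assume
$$f=\zeta+\bar\zeta+F(x,y),\qquad y=\log|z|^2,$$
with the same gradient bound.

Put $\xi=\log z$ and $p(y)=h_y$, so that $p>0$ and $p'>0$. In the coordinates $(\zeta,\xi)$,
$$g_{\zeta\bar\zeta}=1+\varphi_{xx},\qquad g_{\xi\bar\zeta}=p+i\varphi_{xy},\qquad g_{\xi\bar\xi}=p^2+\varepsilon p'+\varphi_{yy}.$$
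Also $f_\zeta=1-iF_x$ and $f_\xi=F_y$. The vectors
$$W_1=g_{\zeta\bar\zeta}\partial_\xi-g_{\xi\bar\zeta}\partial_\zeta,\qquad W_2=g_{\zeta\bar\xi}\partial_\xi-g_{\xi\bar\xi}\partial_\zeta$$
have squared norms $g_{\zeta\bar\zeta}\det g$ and $g_{\xi\bar\xi}\det g$. By Theorem A and part (2), the functions
$$e_1=\mathrm{Im}\,W_1f=pF_x-\varphi_{xy},\qquad e_2=\mathrm{Re}\,W_2f=pF_y-p^2-\varepsilon p'-\varphi_{yy}$$
are therefore $o(\varepsilon)$ in $L^\infty_{\rm loc}$ of the $(x,y)$-cylinder.

In the sense of distributions,
$$\partial_ye_1-\partial_xe_2=p'F_x .$$
Hence $F_x/\varepsilon\to0$ as distributions. The formula for $e_1$ then gives
$$\varphi_{xy}/\varepsilon\to0\quad\text{as distributions.}\tag{4.6}$$

**The contradiction.** Let
$$\nu=g(\partial_\xi-p\partial_\zeta,\overline{\partial_\xi-p\partial_\zeta})=\varepsilon p'+\varphi_{yy}+p^2\varphi_{xx}\ge0 .$$
The push-forward of $\mathfrak m_t$ to the cylinder is $c_*\varepsilon^{-1}\nu\,dx\,dy$, with $c_*>0$ independent of $t$. Define
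$$\hat\varphi(y)=\varepsilon^{-1}\int\varphi\cos\kappa x\,dx,\qquad\hat\nu(y)=\varepsilon^{-1}\int\nu\cos\kappa x\,dx.$$
Then
$$\hat\varphi''-\kappa^2p^2\hat\varphi=\hat\nu,\qquad\|\hat\nu\|_{L^1}\le C .\tag{4.7}$$
By (4.6), there are constants $c(t)$ with $\hat\varphi-c(t)\to0$ as distributions. Testing (4.7) against a bump function shows that $c(t)$ is bounded. After passing to a subsequence, $\hat\varphi$ converges as a distribution to a constant $c_1$.

Since $p=O(e^y)$ as $y\to-\infty$, the equation $Y''=\kappa^2p^2Y$ has a solution with $Y\to1$ and $Y'\to0$ at $-\infty$. Let $\vartheta$ be a translate of a fixed cutoff, equal to $1$ for $y\le y_0$ and to $0$ for $y\ge y_0+1$.

The function $\Xi=Y\vartheta\cos\kappa x$ extends continuously to $M$ and equals $1$ on $\Gamma$. For all sufficiently negative $y_0$, it satisfies $|\Xi|\le2$. By (4.5),
$$\liminf\int\Xi\,d\mathfrak m_t\ge\frac{1-2a}{1+a}\ge\frac12 .$$

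On the other hand, we can use (4.7) and integrate by parts. There are no boundary terms at $-\infty$, because $\varphi(t)$ is smooth across $z=0$. This gives
$$\int\Xi\,d\mathfrak m_t=c_*\int\hat\varphi\,(2Y'\vartheta'+Y\vartheta'')\,dy\ \longrightarrow\ c_*c_1\int Y'\vartheta'\,dy .$$
The right side tends to $0$ as $y_0\to-\infty$. This contradiction proves (3), and completes the proof of Theorem D. ∎
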